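\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\n}{\mathbf n}
\newcommand{\ind}{\mathbf 1}
\newcommand{\sfC}{\mathsf C}
\newcommand{\sfD}{\mathsf D}
\newcommand{\sfH}{\mathsf H}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ep}{\varepsilon}

\title{Supercritical sharpness for the Ising model on transitive graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the phase transition of the Ising model is sharp from the supercritical side on every transitive graph, with rates that are polynomial in $\beta-\beta_c$.

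For FK-Ising percolation and every $\beta>\beta_c$, the probability of a large finite cluster decays exponentially in the isoperimetric profile. Infinite-range interactions are allowed.

For the Ising model with finite-range interactions and every $\beta>\beta_c$, the truncated two-point function of the plus state decays exponentially, and the correlation length is at most $C(\beta-\beta_c)^{-5}$ near $\beta_c$. The truncated susceptibility is finite for these models, and for all infinite-range models whose isoperimetric profile grows faster than logarithmically.
\end{abstract}

The sharpness theorem of Duminil-Copin and Tassion for the Ising model on a transitive graph \cite[Theorem 2.1]{DT16} gives finite susceptibility and exponential decay for $\beta<\beta_c$. For $\beta>\beta_c$ it gives only a lower bound on the magnetization. Our main result, Theorem~\ref{thm:ising}, extends finite susceptibility and exponential decay to the whole ordered phase. Section~1 deals with the random-cluster representation, and Section~2 builds on it to treat the spins.

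\paragraph{General notation.}
Throughout, $G=(V,E)$ is an infinite, connected, locally finite graph with distance $\mathrm d$ and origin $0$, and $\Lambda_n$ is the ball of radius $n$ around $0$. The couplings $J_{x,y}=J_{y,x}\ge0$ (with $J_{x,x}=0$) are invariant under a transitive group of automorphisms, and $|J|:=\sum_yJ_{0,y}<\infty$. They are \emph{finite-range} if they vanish beyond some distance $R$. Write $J(A,B)=\sum_{x\in A,y\in B}J_{x,y}$. The \emph{minimal cut} of a finite set $S$ and the \emph{isoperimetric profile} are
\[
\Phi(S):=\inf_{A\supset S,\ |A|<\infty}J(A,V\setminus A),
\qquad
I(n):=\inf_{n\le|A|<\infty}J(A,V\setminus A).
\]
Thus $\Phi(S)\ge I(|S|)$.

Given a finite set $\Lambda\ni0$, we merge $V\setminus\Lambda$ into one vertex $g$, with $J_{x,g}:=J(x,V\setminus\Lambda)$. For $U\subset\Lambda$, let $\bar U:=U\cup\{g\}$. An \emph{edge} is a pair with positive coupling. Let $\av\cdot_{U,\beta}$ be the probability measure on $\{\sigma\in\{\pm1\}^{\bar U}:\sigma_g=1\}$ with weights $\exp(\beta\sum_{\{x,y\}\subset\bar U}J_{x,y}\sigma_x\sigma_y)$. The spins outside $\Lambda$ are therefore plus, and those of $\Lambda\setminus U$ are deleted. As $\Lambda\nearrow V$, the measure $\av\cdot_{\Lambda,\beta}$ converges to the plus state $\av\cdot^+_\beta$, and $\av\cdot_{\Lambda\setminus S,\beta}$ converges to a state $\av\cdot^+_{V\setminus S,\beta}$. We write $\av{X;Y}=\av{XY}-\av X\av Y$.

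Set $m^*(\beta):=\av{\sigma_0}^+_\beta$ and $\beta_c:=\inf\{\beta:m^*(\beta)>0\}$. We assume that $\beta_c<\infty$, and for $\beta>\beta_c$ we put
\[
t:=\frac{\beta-\beta_c}{\beta}.
\]
It is classical that $\av\cdot^+_\beta$ is also the limit of the states with a positive field tending to zero, which is the definition used in \cite{DT16}. From that paper we use the bound
\begin{equation}\label{eq:mf}
m^*(\beta)^2\ge1-\beta_c^2/\beta^2\qquad\text{for }\beta>\beta_c. \tag{MF}
\end{equation}

\section{FK-Ising percolation}

\subsection{The main result}

For $U\subset\Lambda$, the FK-Ising measure $\phi_{U,\beta}$ gives to a set $\omega$ of edges of $\bar U$, called open, a probability proportional to
\[
2^{k(\omega)}\prod_{e\in\omega}r_e,\qquad r_e:=e^{2\beta J_e}-1,
\]
where $k(\omega)$ is the number of components of $(\bar U,\omega)$. The wired measure $\phi^1_\beta$ is the weak limit of $\phi_{\Lambda,\beta}$ as $\Lambda\nearrow V$. Let $\sfC_B$ be the set of vertices connected to $B$ in $\omega$. For a finite set $S$, define the \emph{boundary magnetization}
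\[
\psi_\beta(S):=\sum_{x\in S}\sum_{y\notin S}J_{x,y}\av{\sigma_y}^+_{V\setminus S,\beta}.
\]

\begin{theorem}\label{thm:fk}
Let $\beta>\beta_c$.
\begin{enumerate}
\item For every finite $S\subset V$, we have $\psi_\beta(S)\ge t^2\,\Phi(S)$.
\item We have $\phi^1_\beta\big[e^{\beta t^3\Phi(\sfC_0)/8}\,\ind_{|\sfC_0|<\infty}\big]\le1$. In particular,
\[
\phi^1_\beta[n\le|\sfC_0|<\infty]\le e^{-\beta t^3I(n)/8}\quad\text{for all }n\ge1.
\]
\item If $J$ is finite-range, there exists $c=c(G,J)>0$ such that
\[
\phi^1_\beta[0\lr\Lambda_n^c,\ |\sfC_0|<\infty]\le e^{-c\beta t^3n}\quad\text{for all }n\ge0.
\]
\end{enumerate}
\end{theorem}

Here is the idea of the proof. The quantity $\varphi_\beta(S)$ of \cite{DT16} measures how well the boundary of $S$ is connected to the origin inside $S$. The quantity $\psi_\beta(S)$ measures how well it is connected to infinity outside $S$. The difficulty is that deleting $S$ might destroy the order around it. We rule this out by proving a finite-volume form of the differential inequality
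\begin{equation}\label{eq:idea}
\frac{d}{d\beta}\big(\beta\,\psi_\beta(S)\big)\ge m^*(\beta)^2\,\Phi(S).
\end{equation}
Together with \eqref{eq:mf}, it gives Item~1. A finite cluster with a large minimal cut therefore has, on average, many contacts with the infinite clusters of a slightly thinned configuration. Each contact has a chance to be open, and this gives Item~2. Item~3 then follows from a geometric lemma.

\subsection{Comments and consequences}

\begin{description}
\item[Bibliographical comments.] On $\bbZ^d$ with $d\ge3$, estimates like Items~2 and~3, with unspecified rates, come from Bodineau's slab theorem \cite{Bod05} (see also \cite{Sev24}) and Pisztora's coarse graining \cite{Pis96}. For nearest-neighbor Bernoulli percolation on an arbitrary transitive graph, they were proved by Diskin, Easo, Radhakrishnan, Sudakov and Tassion \cite{DERST26}, by an exploration that relies on independence. Our proof of Item~1 uses correlation inequalities for spins, and it does not apply to Bernoulli percolation.

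\item[Origin of the arguments.] Inequality \eqref{eq:idea} is modeled on the lower bound of Lebowitz and Pfister \cite{LP81} for the derivative of the surface tension. For the relation between surface tension and boundary fields in a half-space, see Fr\"ohlich and Pfister \cite{FP87}. The passage from Item~1 to Item~2 adapts a sprinkling argument of Hutchcroft \cite{Hut23a} for Bernoulli percolation, which is also used in \cite{DERST26}.

\item[Role of transitivity.] The constants in Items~1 and~2 are universal. For these items, transitivity only serves to make the bound \eqref{eq:mf} available at every vertex.
\end{description}

\subsection{Preliminaries}

We work in a fixed finite set $\Lambda\ni0$. For $A\subset\Lambda$, let $\partial A$ be the set of edges between $A$ and $\bar\Lambda\setminus A$, and let $J(\partial A)$ be the sum of their couplings. A function $a:\Lambda\to[0,\infty)$ is extended by $a_g=0$, and we write $a(A)=\sum_{x\in A}a_x$. For $S\subset\Lambda$, set
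\[
\Phi^a_\Lambda(S):=\min_{S\subset A\subset\Lambda}\big(J(\partial A)+a(\Lambda\setminus A)\big),
\qquad \Phi_\Lambda(S):=\Phi^0_\Lambda(S)\ge\Phi(S).
\]

\paragraph{Correlation inequalities.}
Let $\av\cdot^h$ be the measure $\av\cdot_{U,\beta}$ tilted by $\exp(\sum_yh_y\sigma_y)$, where $h\ge0$. By Griffiths' inequalities, $\av{\sigma_y}^h$ is nonnegative, and nondecreasing in the fields and the couplings. By the GHS inequality \cite{GHS70}, $u\mapsto\av{\sigma_y}^{uh}$ is concave on $[0,\infty)$. Lebowitz's inequality \cite{Leb77} states that
\begin{equation}\label{eq:leb}
\av{\sigma_y\sigma_z}^h-\av{\sigma_y\sigma_z}^0\ge\big|\av{\sigma_y}^h\av{\sigma_z}^0-\av{\sigma_y}^0\av{\sigma_z}^h\big|.
\end{equation}

\paragraph{Random-cluster measures.}
The following facts can be found in \cite{Gri06}. Set $p_e=1-e^{-2\beta J_e}$.
\begin{itemize}
\item Give the spin $+1$ to the cluster of $g$, and independent uniform spins to the other clusters of $\omega\sim\phi_{U,\beta}$. The result has law $\av\cdot_{U,\beta}$. In particular, $\av{\sigma_y}_{U,\beta}=\phi_{U,\beta}[y\lr g]$.
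\item Given the other edges, $e$ is open with probability $p_e$ if they connect its endpoints, and $p_e/(2-p_e)$ otherwise. The corresponding odds are $r_e$ and $r_e/2$.
\item Let $A\subset U$. Given the edges inside $A$, and given that all edges leaving $A$ are closed, the rest of the configuration has law $\phi_{U\setminus A,\beta}$.
\item (Holley's criterion.) Let $\mu,\mu'$ be strictly positive measures on configurations. If $\mu[e\text{ open}\mid\xi\text{ off }e]\ge\mu'[e\text{ open}\mid\xi'\text{ off }e]$ for all $e$ and all $\xi\supset\xi'$, then $\mu$ dominates $\mu'$.
\end{itemize}

\subsection{Proof of Item 1}

The next lemma includes a weight $a$, which will be needed in Section~2.

\begin{lemma}\label{lem:boundary}
Let $\beta>\beta_c$, $S\subset\Lambda$, $U=\Lambda\setminus S$ and $a:\Lambda\to[0,\infty)$. Then
\[
\sum_{y\in\bar U}\big(J(S,y)+a_y\big)\av{\sigma_y}_{U,\beta}\ge(1-\beta_c/\beta)^2\,\Phi^a_\Lambda(S).
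\]
\end{lemma}

To obtain Item~1, take $a=0$ and let $\Lambda\nearrow V$. The left side tends to $\psi_\beta(S)$ by dominated convergence.

\begin{proof}[Proof of Lemma~\ref{lem:boundary}]
Write $\av\cdot=\av\cdot_{U,\beta}$ and $m^*=m^*(\beta)>0$. For $y\in\bar U$, set
\[
b_y=J(S,y)+a_y,\qquad N=\sum_{z\in\bar U}b_z\sigma_z,\qquad m_y=\av{\sigma_y},\qquad v_y=\av{\sigma_y;N}\ge0.
\]
We must bound $\Psi(\beta):=\av N$ from below.

Fixing the spins of $S$ to $+1$ in $\av\cdot_{\Lambda,\beta}$ produces the field $\beta J(S,\cdot)\le\beta b$ on $U$. Hence the inequalities of Griffiths and GHS give
\begin{equation}\label{eq:ghs}
m^*\le\av{\sigma_y}_{\Lambda,\beta}\le\av{\sigma_y}^{\beta b}\le m_y+\beta v_y\qquad\text{for all }y\in\bar U.
\end{equation}
Define $u:\bar\Lambda\to[0,1]$ by
\[
u_y=\frac{m_y}{m_y+\beta v_y}\quad\text{on }\bar U,\qquad u_y=0\quad\text{on }S.
\]
Note that $u_g=1$. By \eqref{eq:ghs}, we have $m_y\ge m^*u_y$, and therefore
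\begin{equation}\label{eq:psi}
\Psi(\beta)\ge(m^*)^2\sum_{y\in\bar U}b_yu_y.
\end{equation}

Now apply \eqref{eq:leb} with $h=\ep b$, divide by $\ep$ and let $\ep\searrow0$. This gives $\av{\sigma_y\sigma_z;N}\ge|v_ym_z-v_zm_y|$ for $y,z\in\bar U$. Using \eqref{eq:ghs} again,
\[
\beta\av{\sigma_y\sigma_z;N}\ge(m_y+\beta v_y)(m_z+\beta v_z)\,|u_y-u_z|\ge(m^*)^2|u_y-u_z|.
\]
Since $\Psi'(\beta)=\sum_{\{y,z\}\subset\bar U}J_{y,z}\av{\sigma_y\sigma_z;N}$, we may sum this over edges and add \eqref{eq:psi} to get
\[
\frac d{d\beta}\big(\beta\Psi(\beta)\big)\ge(m^*)^2\Big(\sum_{\{y,z\}\subset\bar\Lambda}J_{y,z}|u_y-u_z|+\sum_{y\in\Lambda}a_yu_y\Big).
\]
For $\ell\in(0,1)$, the level set $A_\ell=\{y:u_y\le\ell\}$ satisfies $S\subset A_\ell\subset\Lambda$. The bracket above equals
\[
\int_0^1\big(J(\partial A_\ell)+a(\Lambda\setminus A_\ell)\big)\,d\ell\ge\Phi^a_\Lambda(S).
\]
We integrate from $\beta_c$ to $\beta$, using \eqref{eq:mf} and $\Psi(\beta_c)\ge0$:
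\[
\beta\Psi(\beta)\ge\Phi^a_\Lambda(S)\int_{\beta_c}^\beta\Big(1-\frac{\beta_c^2}{\gamma^2}\Big)d\gamma=\frac{(\beta-\beta_c)^2}{\beta}\,\Phi^a_\Lambda(S).\qedhere
\]
\end{proof}

\subsection{Proof of Item 2}

From now on $\beta>\beta_c$ is fixed, and we often omit it from the notation. Set
\begin{equation}\label{eq:constants}
\delta:=\frac{\beta t}2,\qquad\beta':=\beta-\delta,\qquad s:=\frac{t^2}4,\qquad\kappa:=\delta s=\frac{\beta t^3}8.
\end{equation}
Then $\beta'=\beta_c+\delta$, so that $(1-\beta_c/\beta')^2\ge s$.

\begin{lemma}\label{lem:sprinkle}
Let $S\subset\Lambda$, $a:\Lambda\to[0,\infty)$ and $\omega\sim\phi_{\Lambda,\beta}$. Let $B$ be obtained by adding to $S$ each $x\in\Lambda$ with probability $1-e^{-\delta a_x}$, independently of the other vertices and of $\omega$. Then
\[
\bbE\big[\ind_{g\notin\sfC_B}\,e^{\kappa\Phi^a_\Lambda(\sfC_B)}\big]\le1.
\]
\end{lemma}

For $a=0$, the lemma says that
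\begin{equation}\label{eq:moment}
\phi_\Lambda\big[\ind_{g\notin\sfC_S}\,e^{\kappa\Phi_\Lambda(\sfC_S)}\big]\le1\qquad\text{for every }S\subset\Lambda.
\end{equation}
Let us deduce Item~2. Fix a finite set $C$. If $C\subset\Lambda_n\subset\Lambda$, the probability that an open edge joins $C$ to the complement of $\Lambda_n$ is at most $2\beta J(C,V\setminus\Lambda_n)$, which tends to $0$ as $n\to\infty$. Hence $\phi_\Lambda[\sfC_0=C]\to\phi^1_\beta[\sfC_0=C]$. The first claim of Item~2 follows from \eqref{eq:moment} and Fatou's lemma, applied to the sum over $C$. The second is Markov's inequality.

\begin{proof}[Proof of Lemma~\ref{lem:sprinkle}]
Let $p'_e=1-e^{-2\beta'J_e}$. Obtain $\omega'\subset\omega$ by keeping each open edge independently with probability $p'_e/p_e$. Let $K$ be the cluster of $g$ in $\omega'$. On the event $\mathcal E=\{g\notin\sfC_B\}$, the sets $\sfC_B$ and $K$ are disjoint, and we put
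\[
T:=J(\sfC_B,K)+a(K).
\]
The lemma follows from the next two claims and Jensen's inequality, applied conditionally on $(B,\sfC_B)$.

\medskip\noindent\emph{Claim 1: $\bbE[\ind_{\mathcal E}\,e^{\delta T}]\le1$.}

\smallskip
Condition on $\omega'$, which determines $K$. Condition also on $B\setminus K$ and on the state in $\omega$ of the edges with no endpoint in $K$. These data determine the set $X$ of vertices joined to $B\setminus K$ by $\omega$-open paths avoiding $K$. If $\mathcal E$ occurs, then $\sfC_B=X$, the set $B$ misses $K$, and all edges between $X$ and $K$ are closed in $\omega$.

An edge $e$ between $X$ and $K$ is not in $\omega'$. Given $\omega'$ and the state in $\omega$ of all other edges, the odds that $e\in\omega$ are thus at least
\[
\Big(1-\frac{p'_e}{p_e}\Big)\frac{r_e}2=\frac{e^{2\delta J_e}-1}2\ge e^{\delta J_e}-1.
\]
So $e$ is closed with conditional probability at most $e^{-\delta J_e}$. Independently, $B$ misses $K$ with probability at most $e^{-\delta a(K)}$. The conditional probability of $\mathcal E$ is therefore at most $e^{-\delta J(X,K)-\delta a(K)}$, which proves the claim.

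\medskip\noindent\emph{Claim 2: On $\mathcal E$, we have $\bbE[T\mid B,\sfC_B]\ge s\,\Phi^a_\Lambda(\sfC_B)$.}

\smallskip
Condition on $B$ and on $\sfC_B=C$, and let $U=\Lambda\setminus C$. In the rest of the proof we restrict $\omega$ and $\omega'$ to $\bar U$. Then $\omega$ has law $\phi_{U,\beta}$.

Fix an edge $e$, and condition further on $\omega'$ being equal to $\xi$ off $e$. The probability that $e\in\omega'$ is $p'_e/p_e$ times an average of $\phi_{U,\beta}[e\text{ open}\mid\zeta\text{ off }e]$ over configurations $\zeta\supset\xi$. It equals $p'_e$ if $\xi$ connects the endpoints of $e$. In all cases it is at least $p'_e/(2-p_e)\ge p'_e/(2-p'_e)$. By Holley's criterion, $\omega'$ dominates $\phi_{U,\beta'}$. Consequently
\[
\bbE[T\mid B,\sfC_B=C]\ge\sum_{y\in\bar U}\big(J(C,y)+a_y\big)\av{\sigma_y}_{U,\beta'},
\]
and Lemma~\ref{lem:boundary} at $\beta'$ completes the proof.
\end{proof}

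\subsection{Proof of Item 3}

Item~3 follows from Item~2, Markov's inequality and the next lemma. The lemma is purely geometric, and we include its proof for completeness.

\begin{lemma}\label{lem:geometry}
Assume that $J$ is finite-range and that $\beta_c<\infty$. There exists $c=c(G,J)>0$ such that $I(n)\ge c\sqrt n$ for all $n$, and $\Phi(S)\ge c\,\mathrm d(0,x)$ whenever $S$ contains a path from $0$ to $x$ along pairs with positive coupling.
\end{lemma}

\begin{proof}
Consider the graph on $V$ formed by the pairs with positive coupling. Its components are isomorphic transitive graphs of finite degree $\Delta$, and they are infinite since $\beta_c<\infty$. As $J$ takes finitely many values, it suffices to bound the number $|\partial A|$ of edges of this graph leaving a finite set $A$.

We use the following standard fact: an infinite connected locally finite transitive graph either has linear volume growth, or satisfies
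\begin{equation}\label{eq:iso}
|\partial A|\ge c_0\sqrt{|A|}\qquad\text{for all finite }A,
\end{equation}
for some $c_0>0$. Indeed, growth that is not linear is at least quadratic by the theorems of Gromov and Trofimov (see \cite{TT21}), and this implies \eqref{eq:iso} by the inequality of Coulhon and Saloff-Coste (see \cite{LMS08} for transitive graphs). Linear growth would give infinitely many disjoint cutsets of bounded size around $0$. Since each edge is closed with conditional probability at least $1-p_e$, this would force $\beta_c=\infty$. So \eqref{eq:iso} holds in each component, hence in $V$. This is the first assertion.

For the second, let $A\supset S$ be finite. We may intersect $A$ with the component of $0$. Let $|y|$ be the distance from $0$ to $y$ in this component, and let $n=|x|\ge\mathrm d(0,x)/R$. For an interval $L\subset\bbZ$, let $A_L=\{y\in A:|y|\in L\}$, and let $b(L)$ be the number of edges from $A_L$ to $V\setminus A$. Set $\alpha=\min\{1,c_0/(6\Delta)\}$ and $c_1=c_0\alpha/4$.

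We claim that each $k\in\{0,\dots,n\}$ lies in an interval $L$ with $b(L)>c_1|L|$. Suppose that this fails for some $k$, and let $v_j=|A_{[k-j,k+j]}|$. Then $v_0\ge1$, and \eqref{eq:iso} gives
\[
c_0\sqrt{v_j}\le c_1(2j+1)+\Delta(v_{j+1}-v_j).
\]
If $v_j\ge\alpha^2(j+1)^2$, it follows that
\[
v_{j+1}\ge\alpha^2(j+1)^2+\frac{c_0\alpha(j+1)}{2\Delta}\ge\alpha^2(j+2)^2.
\]
By induction $v_j\to\infty$, which contradicts the finiteness of $A$.

Take a minimal cover of $\{0,\dots,n\}$ by such intervals. No integer belongs to three of them, so $2|\partial A|\ge c_1(n+1)$.
\end{proof}

\section{The Ising model}

\subsection{The main result}

\begin{theorem}\label{thm:ising}
Let $\beta>\beta_c$ and $t=(\beta-\beta_c)/\beta$.
\begin{enumerate}
\item If $J$ is finite-range, there exists $c=c(G,J)>0$ such that
\[
0\le\av{\sigma_0;\sigma_x}^+_\beta\le e^{-c\beta t^5\,\mathrm d(0,x)}\quad\text{for all }x\in V.
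\]
\item For every $J$,
\[
\sum_{x\in V}\av{\sigma_0;\sigma_x}^+_\beta\le2\sum_{n\ge1}\exp\Big(-\frac{\beta t^8}{3072}\,I(n)\Big).
\]
In particular, the truncated susceptibility is finite if $I(n)/\log n\to\infty$. This condition holds whenever $J$ is finite-range.
\end{enumerate}
\end{theorem}

Combined with \cite[Theorem 2.1]{DT16}, this shows that for every finite-range model on every transitive graph, the truncated two-point function is summable and decays exponentially at \emph{every} $\beta\ne\beta_c$.

For the nearest-neighbor model on $\bbZ^d$ with $d\ge3$, exponential decay for all $\beta>\beta_c$ is a theorem of Duminil-Copin, Goswami and Raoufi \cite{DGR20}. New proofs were found recently by Gunaratnam, Panagiotis, Panis and Severo \cite{GPPS26}, and by Ge, Li, Mei and Xia \cite{GLMX26}, who also treat the half-space. All three rest on coarse graining in Euclidean boxes. To our knowledge, the result was not known on general transitive graphs.

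The proof uses no coarse graining. In the random-current representation, $\av{\sigma_0;\sigma_x}$ is the weight of configurations in which a connected set $D$ containing $0$ and $x$ is not connected to $g$. We bound the cost of this disconnection by the overlap between the laws of $\sigma$ and $-\sigma$ on $D$. By Lemma~\ref{lem:sprinkle}, this overlap is exponentially small in $\Phi(D)$, which gives Item~1. Item~2 does not follow from Item~1 when $G$ has exponential growth or $J$ has infinite range. To prove it, we couple the sets $D$ associated with all the vertices $x$, and show that few of them can enclose a small region.

\subsection{Comments and consequences}

\begin{description}
\item[Near-critical bounds.] Item~1 bounds the correlation length by $C(\beta-\beta_c)^{-5}$ as $\beta\searrow\beta_c$. On $\bbZ^d$ with $d\ge2$ and positive nearest-neighbor couplings, we have $I(n)\ge cn^{(d-1)/d}$. Item~2 then bounds the truncated susceptibility by $C(\beta-\beta_c)^{-8d/(d-1)}$ near $\beta_c$. We do not expect these exponents to be optimal. We know of no earlier polynomial bound on the supercritical correlation length, even on $\bbZ^3$.

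\item[Infinite-range models.] The susceptibility bound on $\bbZ^d$ above needs no decay of $J$ beyond summability. Precise decay rates for some infinite-range models are known at low enough temperature \cite{AK23,ABMRW25}.

\item[The condition on the profile.] The condition $I(n)/\log n\to\infty$ cannot be relaxed to $I(n)\ge c\log n$. On $\bbZ$ with $J_{x,y}$ of order $|x-y|^{-2}$, the profile is logarithmic. For such models, Imbrie and Newman \cite{IN88} found an ordered phase in which the truncated two-point function decays with an arbitrarily small power.

\item[Boundary conditions.] Our results concern the plus state and the wired measure. On $\bbZ^d$, the papers \cite{DGR20,GPPS26} also prove mixing estimates that are uniform in the FK boundary conditions. We do not recover those.

\item[Regularity of the magnetization.] Continuity of $m^*$ above $\beta_c$ was proved by Raoufi \cite{Rao20} on amenable graphs, and by Hutchcroft \cite{Hut23b} on nonamenable unimodular graphs. The following statement, proved in Section~\ref{sec:lip}, covers all finite-range models on transitive graphs.
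\end{description}

\begin{proposition}\label{prop:lip}
If $I(n)/\log n\to\infty$, then $m^*$ is Lipschitz on $[\beta_1,\infty)$ for every $\beta_1>\beta_c$.
\end{proposition}

\subsection{Preliminaries}

\paragraph{Random currents.}
A current $\n$ on $X\subset\bar\Lambda$ assigns a nonnegative integer to each edge of $X$. Its weight is $w(\n)=\prod_e(\beta J_e)^{\n_e}/\n_e!$, and $\partial\n$ is the set of vertices at which its total degree is odd. Connections in $\n$ use the edges with $\n_e>0$. Let $Z(X)$ be the total weight of the currents on $X$ with $\partial\n=\emptyset$. For $A\subset U\subset\Lambda$, let $A^*$ be whichever of $A$ and $A\cup\{g\}$ has even size. Then, summing over currents on $\bar U$,
\[
Z(\bar U)\,\Big\langle\prod_{y\in A}\sigma_y\Big\rangle_U=\sum_{\partial\n=A^*}w(\n).
\]
The switching lemma \cite{GHS70,Aiz82} states that for currents on a common set and any bounded function $f$,
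\begin{equation}\label{eq:switch}
\sum_{\substack{\partial\n_1=A\\ \partial\n_2=B}}f(\n_1+\n_2)w(\n_1)w(\n_2)
=\sum_{\substack{\partial\n_1=A\triangle B\\ \partial\n_2=\emptyset}}f(\n_1+\n_2)w(\n_1)w(\n_2)\ind_{\mathcal F_B}.
\end{equation}
Here $\mathcal F_B$ is the event that each cluster of $\n_1+\n_2$ contains an even number of vertices of $B$.

We also need partition functions with a field $h$ of arbitrary sign. Let $Z(X,h)$ be the average of
\[
\exp\Big(\beta\sum_{\{y,z\}\subset X}J_{y,z}\sigma_y\sigma_z+\sum_{y\in X\setminus\{g\}}h_y\sigma_y\Big)
\]
over uniform spins on $X\setminus\{g\}$, with $\sigma_g=1$. Then $Z(X,0)=Z(X)$. If $g\notin X$, we also have $Z(X,h)=Z(X,-h)$.

\paragraph{Odd edges and FK-Ising percolation.}
For a set $F$ of edges, let $\mathrm{odd}(F)$ be its set of vertices of odd degree. Put $\tau_e=\tanh(\beta J_e)$. For $x\in\Lambda$, define a measure on sets of edges of $\bar\Lambda$ by
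\[
\nu_x(F):=\frac{\ind_{\mathrm{odd}(F)=\{0\}\triangle\{x\}}\prod_{e\in F}\tau_e}{\sum_{F':\,\mathrm{odd}(F')=\emptyset}\prod_{e\in F'}\tau_e}.
\]
It is the image of the weights $w(\n)/Z(\bar\Lambda)$ on $\{\partial\n=\{0\}\triangle\{x\}\}$ under the map $\n\mapsto\{e:\n_e\text{ odd}\}$. Its mass is $\av{\sigma_0\sigma_x}_\Lambda\le1$. Let $\sfD=\sfD(F)$ be the vertex set of the component of $0$ in $F$. By parity, it contains $x$.

Extend $\nu_x$ to pairs $(F,\omega)$, where $\omega$ is obtained by adding to $F$ each edge $e$ independently with probability $\tau_e$. This is the coupling of \cite{GJ09,ADTW19}. It has the following properties.
\begin{itemize}
\item[\bf P1] The marginal of $\omega$ is $\ind_{0\lr x}\,\phi_\Lambda$. Given $\omega$, the set $F$ is uniform among the subsets of $\omega$ with $\mathrm{odd}(F)=\{0\}\triangle\{x\}$.
\item[\bf P2] Given $\sfD=D$ with $g\notin D$, the restriction of $\omega$ to $\bar\Lambda\setminus D$ has law $\phi_{\Lambda\setminus D}$. The edges of $\partial D$ are independent of it and of each other, and are open with odds $r_e/2$.
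\end{itemize}
Indeed, the weight of an admissible pair $F\subset\omega$ is proportional to $\prod_{e\in\omega}\tau_e/(1-\tau_e)=\prod_{e\in\omega}r_e/2$, with a constant that does not depend on $x$. The number of admissible $F$ is $2^{|\omega|-|\bar\Lambda|+k(\omega)}\ind_{0\lr x}$. Since $\nu_0$ is a probability measure, this gives \textbf{P1}. Given $\sfD=D$, the set $F$ has no edge in $\partial D$, and its restriction to $\bar\Lambda\setminus D$ is an even subgraph with weight $\prod\tau_e$. The same computation on $\bar\Lambda\setminus D$ gives \textbf{P2}.

\subsection{Proof of Item 1}

Recall \eqref{eq:constants} and set $\lambda:=\kappa s/2=\beta t^5/64$. The following lemma holds for every $J$.

\begin{lemma}\label{lem:corr}
For every $x\in\Lambda$, we have $\av{\sigma_0;\sigma_x}_\Lambda\le\nu_x\big[\ind_{g\notin\sfD}\,e^{-\lambda\Phi_\Lambda(\sfD)}\big]$.
\end{lemma}

If $J$ is finite-range and $g\notin\sfD$, Lemma~\ref{lem:geometry} gives $\Phi_\Lambda(\sfD)\ge c\,\mathrm d(0,x)$. Since $\nu_x$ has mass at most $1$, the upper bound of Item~1 follows by letting $\Lambda\nearrow V$. The lower bound is Griffiths' inequality.

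We need two lemmas to prove Lemma~\ref{lem:corr}. The first says that the spins of a set with a large minimal cut distinguish the plus phase from the minus phase.

\begin{lemma}\label{lem:overlap}
Let $D\subset\Lambda$, and let $\mu$ be the law of $(\sigma_y)_{y\in D}$ under $\av\cdot_\Lambda$. Then
\[
\sum_{\eta\in\{\pm1\}^D}\sqrt{\mu(\eta)\mu(-\eta)}\le e^{-\lambda\Phi_\Lambda(D)}.
\]
\end{lemma}

\begin{proof}
By the max-flow min-cut theorem, there is a weighted family of paths from $D$ to $g$, of total weight $\Phi_\Lambda(D)$, such that the paths through each edge $e$ have total weight at most $J_e$. Let $f_y$ be the weight of the paths starting at $y$. Then $f$ vanishes outside $D$, and
\begin{equation}\label{eq:flow}
f(\Lambda)=\Phi_\Lambda(D),\qquad f(A)\le J(\partial A)\quad\text{for all }A\subset\Lambda.
\end{equation}
Let $\ep=\kappa/2$ and $M(\sigma)=\ep\sum_yf_y\sigma_y$. Since $M$ is odd,
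\[
2\sqrt{\mu(\eta)\mu(-\eta)}\le\mu(\eta)e^{-M(\eta)}+\mu(-\eta)e^{-M(-\eta)}.
\]
It therefore suffices to bound $\av{e^{-M}}_\Lambda$.

Let $B$ be as in Lemma~\ref{lem:sprinkle}, with $S=\emptyset$ and $a=sf/2$. Then $\delta a=\ep f$, so $B$ misses a given set $C$ with probability $e^{-\ep f(C)}$. Below, products run over the clusters $C$ of $\omega$ that do not contain $g$. We use the inequality $\cosh u\le2\cosh u-1=e^{-u}+(1-e^{-u})e^u$ to get
\begin{align*}
\av{e^{-M}}_\Lambda&=\phi_\Lambda\Big[e^{-\ep f(\sfC_g)}\prod_C\cosh(\ep f(C))\Big]\\
&\le\phi_\Lambda\Big[e^{-\ep f(\sfC_g)}\prod_C\Big(e^{-\ep f(C)}+(1-e^{-\ep f(C)})e^{\ep f(C)}\Big)\Big]
=\bbE\big[\ind_{g\notin\sfC_B}\,e^{\ep f(\sfC_B)}\big].
\end{align*}
If $\sfC_B\subset A\subset\Lambda$, then \eqref{eq:flow} and $s\le1$ give
\[
\kappa\big(J(\partial A)+a(\Lambda\setminus A)\big)\ge2\ep f(A)+\ep sf(\Lambda\setminus A)\ge\ep f(\sfC_B)+\ep sf(\Lambda).
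\]
Hence $\ep f(\sfC_B)\le\kappa\Phi^a_\Lambda(\sfC_B)-\lambda\Phi_\Lambda(D)$ whenever $g\notin\sfC_B$. Lemma~\ref{lem:sprinkle} now yields $\av{e^{-M}}_\Lambda\le e^{-\lambda\Phi_\Lambda(D)}$.
\end{proof}

For $K\subset\bar\Lambda$ containing $g$, let $W(K)$ be the sum of $w(\n_1)w(\n_2)$ over pairs of sourceless currents on $K$ whose sum connects all of $K$.

\begin{lemma}\label{lem:identity}
For $U\subset\Lambda$ and $h\in\mathbb R^U$,
\[
Z(\bar U,h)\,Z(\bar U,-h)=\sum_{K:\ g\in K\subset\bar U}W(K)\,Z(U\setminus K,h)^2.
\]
\end{lemma}

\begin{proof}
Let $\theta_y=\tanh h_y$ and $\theta^A=\prod_{y\in A}\theta_y$. Since $e^{\pm h_y\sigma_y}=(1\pm\theta_y\sigma_y)\cosh h_y$, the left side equals
\[
\prod_{y\in U}\cosh^2h_y\sum_{A_1,A_2\subset U}\theta^{A_1}(-\theta)^{A_2}\sum_{\partial\n_1=A_1^*,\ \partial\n_2=A_2^*}w(\n_1)w(\n_2).
\]
Fix the cluster $K$ of $g$ in $\n_1+\n_2$. Both currents vanish on the edges leaving $K$, so the sum factorizes. The factor coming from $U\setminus K$ is $Z(U\setminus K,h)Z(U\setminus K,-h)=Z(U\setminus K,h)^2$. The factor coming from $K$ is
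\[
\prod_{y\in K\setminus\{g\}}\cosh^2h_y\sum_{A_1,A_2\subset K\setminus\{g\}}\theta^{A_1}(-\theta)^{A_2}\,W(K;A_1,A_2),
\]
where $W(K;A_1,A_2)$ is defined like $W(K)$, but with sources $A_1^*$ and $A_2^*$.

By \eqref{eq:switch}, $W(K;A_1,A_2)=W(K;A_1\triangle A_2,\emptyset)$. Once $A=A_1\triangle A_2$ is fixed, the remaining sum is a product over vertices. A vertex $y\in A$ contributes $\theta_y-\theta_y=0$, and a vertex $y\notin A$ contributes $1-\theta_y^2=\cosh^{-2}h_y$. Only $A=\emptyset$ survives, and the factor equals $W(K)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:corr}]
By \eqref{eq:switch},
\[
\av{\sigma_0;\sigma_x}_\Lambda=\frac1{Z(\bar\Lambda)^2}\sum_{\substack{\partial\n_1=\{0\}\triangle\{x\}\\ \partial\n_2=\emptyset}}w(\n_1)w(\n_2)\,\ind[x\not\lr g\text{ in }\n_1+\n_2].
\]
Fix the component $D$ of $0$ in the odd edges of $\n_1$, and let $U=\Lambda\setminus D$. If the indicator equals $1$, then $g\notin D$ and no vertex of $D$ is connected to $g$. This remains true when $\n_1$ is replaced by its restriction to $\bar U$. The event that the component equals $D$ depends only on the edges meeting $D$, and it forces $\n_1$ to be even on $\partial D$. Given this event, the restriction of $\n_1$ to $\bar U$ is therefore a sourceless current with weight $w$. Thus
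\[
\av{\sigma_0;\sigma_x}_\Lambda\le\nu_x[\ind_{g\notin\sfD}\,Q(\sfD)],
\]
where $Q(D)$ is the probability that $D$ is not connected to $g$ in the sum of two independent sourceless currents, one on $\bar U$ and one on $\bar\Lambda$. Decomposing according to the cluster of $g$ in this sum,
\begin{equation}\label{eq:Q}
Q(D)=\frac1{Z(\bar U)Z(\bar\Lambda)}\sum_{K:\ g\in K\subset\bar U}W(K)\,Z(U\setminus K)\,Z(\Lambda\setminus K).
\end{equation}

For $\eta\in\{\pm1\}^D$ and $y\in U$, set
\[
q(\eta)=2^{-|D|}\exp\Big(\beta\sum_{\{z,z'\}\subset D}J_{z,z'}\eta_z\eta_{z'}\Big),\qquad h^\eta_y=\beta\sum_{z\in D}J_{y,z}\eta_z.
\]
With $\mu$ as in Lemma~\ref{lem:overlap}, fixing the spins of $D$ gives
\[
Z(\Lambda\setminus K)=\sum_\eta q(\eta)Z(U\setminus K,h^\eta),
\qquad
\mu(\eta)=q(\eta)\,e^{\beta\sum_{z\in D}J_{z,g}\eta_z}\,\frac{Z(\bar U,h^\eta)}{Z(\bar\Lambda)}.
\]
By the Cauchy--Schwarz inequality and Lemma~\ref{lem:identity}, applied with the fields $0$ and $h^\eta$,
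\[
\sum_KW(K)Z(U\setminus K)Z(U\setminus K,h^\eta)\le Z(\bar U)\sqrt{Z(\bar U,h^\eta)Z(\bar U,-h^\eta)}.
\]
Insert this in \eqref{eq:Q}. Since $q(-\eta)=q(\eta)$ and $h^{-\eta}=-h^\eta$, we obtain
\[
Q(D)\le\sum_\eta q(\eta)\frac{\sqrt{Z(\bar U,h^\eta)Z(\bar U,-h^\eta)}}{Z(\bar\Lambda)}=\sum_\eta\sqrt{\mu(\eta)\mu(-\eta)}.
\]
Lemma~\ref{lem:overlap} concludes the proof.
\end{proof}

The last bound expresses that a region disconnected from $g$ cannot prefer a sign. A version of this principle, for the product of two Ising configurations in large boxes, appears in \cite{GLMX26}.

\subsection{Proof of Item 2}

For a configuration $\omega$ and an $\omega$-connected set $D\subset\Lambda$ containing $0$, define the \emph{hull}
\[
\sfH(D,\omega):=\{z\in\sfC_0:\text{ every open path from $z$ to $g$ meets }D\}.
\]
It satisfies $D\subset\sfH(D,\omega)\subset\Lambda$. Under $\nu_x$, on the event $g\notin\sfD$, we write $\sfH=\sfH(\sfD,\omega)$. We will show that the minimal cut of $\sfH$ is comparable to that of $\sfD$, and that few vertices $x$ give a small hull.

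\begin{lemma}\label{lem:hull}
For $D\subset\Lambda$ with $\nu_x[\sfD=D]>0$, we have $\nu_x\big[e^{\kappa\Phi_\Lambda(\sfH)}\bigm|\sfD=D\big]\le e^{6\beta\Phi_\Lambda(D)}$.
\end{lemma}

\begin{lemma}\label{lem:count}
For every nonincreasing function $\rho:\{1,2,\dots\}\to[0,\infty)$,
\[
\sum_{x\in\Lambda}\nu_x\big[\ind_{g\notin\sfD}\,\rho(|\sfH|)\big]\le2\sum_{n\ge1}\rho(n).
\]
\end{lemma}

Let us first deduce Item~2. Set $\lambda':=\lambda\kappa/(6\beta)=\beta t^8/3072$. By Lemma~\ref{lem:hull} and Jensen's inequality, $\lambda'\nu_x[\Phi_\Lambda(\sfH)\mid\sfD=D]\le\lambda\Phi_\Lambda(D)$. A second use of Jensen's inequality, together with $\Phi_\Lambda(\sfH)\ge I(|\sfH|)$, gives
\[
e^{-\lambda\Phi_\Lambda(D)}\le\nu_x\big[e^{-\lambda'I(|\sfH|)}\bigm|\sfD=D\big].
\]
Lemmas~\ref{lem:corr} and~\ref{lem:count} then imply that
\begin{equation}\label{eq:chi}
\sum_{x\in\Lambda}\av{\sigma_0;\sigma_x}_\Lambda\le2\sum_{n\ge1}e^{-\lambda'I(n)}.
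\end{equation}
The bound of Item~2 follows by Fatou's lemma as $\Lambda\nearrow V$. For finite-range models, $I(n)\ge c\sqrt n$ by Lemma~\ref{lem:geometry}.

\begin{proof}[Proof of Lemma~\ref{lem:hull}]
Choose $A$ with $D\subset A\subset\Lambda$ and $J(\partial A)=\Phi_\Lambda(D)$. Let $\bbP$ be the law described in \textbf{P2}. Let $\xi$ be the restriction of $\omega$ to $\bar\Lambda\setminus A$, and let $Y=\omega\cap\partial A$. Under $\bbP$, opening an edge $e\in\partial A$ multiplies the probability of a configuration by at most $r_e$. Given $Y=\emptyset$, the law of $\xi$ is $\phi_{\Lambda\setminus A}$. Therefore
\begin{equation}\label{eq:density}
\bbP[\xi=\xi_0,\ Y=Y_0]\le\phi_{\Lambda\setminus A}(\xi_0)\prod_{e\in Y_0}r_e.
\end{equation}

Let $Y'\subset Y$ consist of the edges whose endpoint outside $A$ is not connected to $g$ in $\xi$, and let $B(Y')$ be the set of these endpoints. A vertex of $\sfH\setminus A$ is not connected to $g$ in $\xi$, but it is connected to $0\in A$ in $\omega$. Its cluster in $\xi$ thus meets $B(Y')$. This shows that
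\[
\sfH\subset A\cup\sfC_{B(Y')}(\xi)\qquad\text{and}\qquad g\notin\sfC_{B(Y')}(\xi).
\]
Moreover, for any fixed $B\subset\Lambda\setminus A$,
\[
\phi_{\Lambda\setminus A}\big[\ind_{g\notin\sfC_B}e^{\kappa\Phi_\Lambda(A\cup\sfC_B)}\big]
=\phi_\Lambda\big[\ind_{g\notin\sfC_{A\cup B}}e^{\kappa\Phi_\Lambda(\sfC_{A\cup B})}\bigm|\partial A\text{ closed}\big]\le e^{2\beta J(\partial A)}.
\]
Here we used \eqref{eq:moment} and $\phi_\Lambda[\partial A\text{ closed}]\ge e^{-2\beta J(\partial A)}$. Summing over the possible values of $Y$ and $Y'$ with the help of \eqref{eq:density}, we get
\[
\nu_x\big[e^{\kappa\Phi_\Lambda(\sfH)}\bigm|\sfD=D\big]\le e^{2\beta J(\partial A)}\prod_{e\in\partial A}(1+2r_e)\le e^{6\beta J(\partial A)},
\]
because $1+2r_e\le(1+r_e)^2=e^{4\beta J_e}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:count}]
Fix $\omega$. We construct on one probability space a family $(F_x)_{x\in\sfC_0\cap\Lambda}$, where $F_x$ is uniform among the subsets of $\omega$ with $\mathrm{odd}(F_x)=\{0\}\triangle\{x\}$. The construction is the backbone exploration of \cite{Aiz82}, run for all targets $x$ with the same coins.

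Order the edges of $\omega$ and attach an independent fair coin to each. For a target $x$, start a walker at $v=0$, and let $\mathcal R=\omega$ be the set of undecided edges. While $v\ne x$, take the first edge $e=\{v,v'\}$ of $\mathcal R$ at $v$, and decide it as follows.
\begin{itemize}
\item If $e$ lies on a cycle of $\mathcal R$, put $e$ in $F_x$ if and only if its coin shows heads.
\item If $e$ is a bridge of $\mathcal R$, put $e$ in $F_x$ if and only if $x$ is on the side of $v'$.
\end{itemize}
Then remove $e$ from $\mathcal R$, and move the walker to $v'$ if $e$ was put in $F_x$. When the walker reaches $x$, complete $F_x$ with a uniform even subgraph of $\mathcal R$.

At every step $v$ and $x$ are connected in $\mathcal R$, so the procedure is well defined. Consider a uniform subset $F$ of $\mathcal R$ with $\mathrm{odd}(F)=\{v\}\triangle\{x\}$. It contains a given edge of a cycle with probability $1/2$, as one sees by taking the symmetric difference with the cycle. By parity, it contains a bridge exactly when the bridge separates $v$ from $x$. Hence $F_x$ has the required law.

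Let $D_x=\sfD(F_x)$, which contains every vertex visited by the walker. Let $\mathcal X=\{x:g\notin D_x\}$, and put $H_x=\sfH(D_x,\omega)$ for $x\in\mathcal X$. We claim that
\begin{equation}\label{eq:tournament}
x\in H_y\quad\text{or}\quad y\in H_x\qquad\text{for all distinct }x,y\in\mathcal X.
\end{equation}
The explorations for $x$ and $y$ agree until the walker reaches one of the two targets, or examines a bridge $e$ separating them in $\mathcal R$. In the first case, if it reaches $x$ say, then $x\in D_y\subset H_y$. In the second case, one of the targets, say $x$, is not connected to $g$ in $\mathcal R\setminus\{e\}$. Every other edge of $\omega$, including $e$, has an endpoint visited by the common part of the two walks, hence an endpoint in $D_y$. So every open path from $x$ to $g$ meets $D_y$, and $x\in H_y$. This proves \eqref{eq:tournament}.

Let $k$ be the number of $x\in\mathcal X$ with $|H_x|\le n$. Since $x\in H_x$, counting pairs in \eqref{eq:tournament} gives $\binom k2\le k(n-1)$, so $k\le2n-1$. The $j$-th smallest of the numbers $|H_x|$ is therefore at least $\lceil j/2\rceil$, and
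\[
\sum_{x\in\mathcal X}\rho(|H_x|)\le\sum_{j\ge1}\rho(\lceil j/2\rceil)=2\sum_{n\ge1}\rho(n).
\]
Average over the construction and over $\omega\sim\phi_\Lambda$. By \textbf{P1}, the left side becomes the sum in the statement.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:lip}}\label{sec:lip}

We use the comparison between the derivatives in $\beta$ and in the field from \cite{ABF87}. In its three-point form, the GHS inequality reads
\[
\av{\sigma_0;\sigma_y\sigma_z}_\Lambda\le\av{\sigma_0;\sigma_y}_\Lambda\av{\sigma_z}_\Lambda+\av{\sigma_0;\sigma_z}_\Lambda\av{\sigma_y}_\Lambda.
\]
It follows that
\[
0\le\frac d{d\beta}\av{\sigma_0}_{\Lambda,\beta}=\sum_{\{y,z\}\subset\bar\Lambda}J_{y,z}\av{\sigma_0;\sigma_y\sigma_z}_{\Lambda,\beta}\le|J|\sum_{y\in\Lambda}\av{\sigma_0;\sigma_y}_{\Lambda,\beta}.
\]
Since $\lambda'$ increases with $\beta$, inequality \eqref{eq:chi} bounds the right side uniformly in $\Lambda$ and in $\beta\ge\beta_1$. The proposition follows by letting $\Lambda\nearrow V$.\qed

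\end{document}
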